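# Super-roughness of non-intersecting O'Connell–Yor polymers on a torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit description, simultaneously for all slopes, of the random surface tension of non-intersecting O'Connell–Yor polymers on a finite torus. Its Monge–Ampère measure is a constant density plus independent exponential atoms at the lattice points. From this we prove the super-roughness prediction of Cardy–Ostlund and Toner–DiVincenzo for the winding numbers of the height function. On a torus of side $n$, these fluctuate on the scale $\sqrt{\log n}$ at every disorder strength, whereas without disorder their fluctuations are bounded. The limit is Gaussian, with amplitude $\frac12(1-(T/T_c)^2)^2$. The expansion of this formula at $T_c$ reproduces the one-loop and two-loop predictions.

**Contents.** 1. Introduction. 2. The law of the spectral curve. 3. Estimates for the Monge–Ampère equation. 4. Proofs of the main theorems.

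## 1. Introduction

### 1.1. The surface tension at all slopes

Fix $n\ge2$ and $L,\beta>0$. Let $Y_r$, $r\in\mathbb Z/n\mathbb Z$, be independent standard Brownian motions.

A *line configuration* is a right-continuous path $x\mapsto\xi(x)\subset\mathbb Z/n\mathbb Z$ on $[0,L]$ with $\xi(L)=\xi(0)$. It has finitely many jumps, each of which moves one element $r$ to a vacant site $r+1$. If there are $j$ lines and $nk$ jumps, the *winding* is $J(\xi)=(j,k)$. The lines are the level lines of a height function $h$, and $j,k$ are its increments around the two cycles of the torus, up to orientation. Set

$$
\mathcal H(\xi)=\sum_r\int_0^L\mathbf 1\{r\in\xi(x)\}\,dY_r(x),\qquad
Z_{j,k}=\int_{J(\xi)=(j,k)}e^{\beta\mathcal H(\xi)}\,d\xi .
$$

Here $d\xi$ is counting measure on the sequence of sets times Lebesgue measure on the jump times. A single line is the polymer of O'Connell and Yor [OY].

The characteristic function of the model and its Ronkin function are

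$$
P(z,W)=\sum_{j,k}(-1)^{(j-1)k}Z_{j,k}z^jW^k,\qquad
R(B)=\int_{[0,2\pi]^2}\log\bigl|P(e^{B_1+i\phi_1},e^{B_2+i\phi_2})\bigr|\frac{d\phi}{4\pi^2}.
\tag{1.1}
$$

As for dimers [KOS], the *surface tension* $\sigma$ is the Legendre transform of the convex function $R$. Its Monge–Ampère measure is $\mu(E)=|\partial\sigma(E)|$. An atom of $\mu$ at $p$ is the area of the set of fields $B$ for which the slope $\nabla R(B)$ is locked at $p$.

**Theorem 1.1.** *On $(0,n)\times(0,\infty)$, almost surely,*

$$
\mu=\pi^2\,dp+\sum_{j=1}^{n-1}\sum_{k\ge1}A_{j,k}\,\delta_{(j,k)} .
$$

*The $A_{j,k}$ are independent exponential random variables with $\mathbb EA_{j,k}=\beta^2L/k$.*

From now on $L=n$, except in Section 2. Put

$$
F(B)=\log\sum_{j,k}Z_{j,k}e^{jB_1+kB_2}.
$$

For $b\in\mathbb R^2$, let $Q_b$ be the probability measure proportional to $e^{\beta\mathcal H+nb\cdot J}d\xi$.

**Theorem 1.2.** *The functions $n^{-2}F(n\,\cdot)$ converge in probability, locally uniformly, to a deterministic convex function $\mathfrak f$. There is an open set $\mathcal U$ on which $\mathfrak f$ is smooth and $\nabla\mathfrak f=(\rho,\kappa)$ is a diffeomorphism onto $(0,1)\times(0,\infty)$. On $\mathcal U$,*

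$$
\det D^2\mathfrak f=(\pi^2+\beta^2/\kappa)^{-1}.
$$

### 1.2. Super-roughness

Without disorder, height functions of this type are described by the Gaussian free field. Their smooth linear statistics and their windings have bounded fluctuations; see [BT] for windings.

With disorder, the renormalization group predicts a *super-rough* phase [CO, TD, HF]. In isotropic coordinates, the surface at scale $\ell$ should feel a white-noise tilt field whose variance per component grows like $\frac{\mathcal A}{2\pi}\log\ell$. The amplitude $\mathcal A$ should be a universal function of temperature. This has two consequences:

- Each macroscopic Fourier mode of $\nabla h$ has variance of order $\log n$. The zero mode is the winding, with variance $\frac{\mathcal A}{2\pi}\log n$ per component.
- Summing over modes gives $4\pi^2\operatorname{Var}(h(x)-h(0))\sim\mathcal A\log^2|x|$.

To our knowledge, neither has been proved for any model in this class, and $\mathcal A$ was known only perturbatively and numerically. We establish the predicted fluctuations of the winding and compute $\mathcal A$.

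**Theorem 1.3.** *Let $b$ be a random point with a density on $\mathcal U$. Given $b$, sample $J$ and $J'$ from $Q_b$ in two independent environments. Then*

$$
\Bigl(b,\frac{J-J'}{\sqrt{\log n}}\Bigr)\Longrightarrow(b,\mathcal G),
$$

*where, given $b$, the vector $\mathcal G$ is centered Gaussian with covariance $2\Sigma(b)$, and*

$$
\Sigma=\frac{\mathcal A}{2\pi}\,\frac{D^2\mathfrak f}{\sqrt{\det D^2\mathfrak f}},
\qquad
\mathcal A=\frac12\Bigl(\frac{\beta^2}{\beta^2+\pi^2\kappa}\Bigr)^2 .
\tag{1.2}
$$

The effect is also visible in any macroscopic disc. For a smooth function $\varphi$ on $\mathbb R^2/\mathbb Z^2$, let

$$
X_\varphi=\frac1n\sum_r\int_0^n\varphi(x/n,r/n)\,\mathbf 1\{r\in\xi(x)\}\,dx .
$$

This is the vertical gradient of $h$ tested against $\varphi$. For a Gaussian free field, the corresponding variance is finite and independent of $n$.

**Corollary 1.4.** *Let $\operatorname{Var}_b$ be the variance over both the environment and $Q_b$. For compact $K\subset\mathcal U$,*

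$$
\liminf_{n\to\infty}\frac1{\log n}\int_K\operatorname{Var}_b(X_\varphi)\,db\ \ge\ \Bigl(\int\varphi\Bigr)^2\int_K\Sigma_{11}(b)\,db .
$$

Both results average over the field $b$, in a window that may be arbitrarily small. We do not prove the two-point $\log^2$ law, which would also require control of the mesoscopic Fourier modes.

### 1.3. High and low temperature limits of the amplitude

In the elastic theory, temperature is measured by the stiffness, whose critical value is that of free fermions. Thus $T/T_c=\pi\sqrt{\det D^2\mathfrak f}$. With $\tau=1-T/T_c$, formula (1.2) reads

$$
\mathcal A=\tfrac12\bigl(1-(T/T_c)^2\bigr)^2=2\tau^2-2\tau^3+\tfrac12\tau^4 .
$$

The first term is the one-loop prediction [CL], and the second is the two-loop prediction [RLW].

As $T\to0$, the amplitude tends to $1/2$. An earlier proposal for an exact amplitude, $2\tau^2(1-\tau)^2$, vanishes in this limit. Its conflict with simulations is discussed in [LS, PRLSW].

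### 1.4. Methods and related literature

**1.4.1. The Burke property and joint laws across slopes.** A related joint law appears in the work of Groathouse, Rassoul-Agha, Seppäläinen and Sorensen [GRSS]. They use the fact that geometric Pitman transforms preserve both polymer partition functions and a product law. This expresses the stationary profiles of all slopes through independent inputs, and a weak-noise limit carries the description to the continuum. Corwin, Gu and Sorensen [CGS] developed a periodic version.

A similar invariance holds at positive density of lines. On a torus, the Pitman transforms move the weights along isospectral tori [ILP], and the Burke property reflects the fact that the density of the weights is constant on those tori. We integrate out the tori in a lattice model and then take the weak-noise limit. The independent inputs that remain are the $A_{j,k}$.

**1.4.2. Spectral curves.** We use the theory of Kenyon, Okounkov and Sheffield [KO, KOS]. The idea that divisor points are canonical coordinates, and enclosed areas are actions, goes back to Flaschka and McLaughlin [FM]. For dimers, see [GK, GI]. McKean and Vaninsky [MV] studied Gibbs measures in action-angle variables. We give a direct proof of the volume identity that we need.

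**1.4.3. Optimal matching.** By Theorem 1.1, $\nabla R$ is an optimal transport map onto a measure with independent masses. The logarithm in Theorem 1.3 therefore has the same origin as that of Ajtai, Komlós and Tusnády [AKT]. Linearizing the Monge–Ampère equation in random matching was proposed in [CLPS] and justified in [AST]. Fluctuations of the displacement are studied in [GH]. Our background measure is non-uniform and infinite, so we give a separate local argument.

**1.4.4. Disordered surfaces.** Kardar [Ka] computed the free energy of continuum lines by the replica method. Among rigorous results, Garban and Sepúlveda [GS] prove a lower bound of free-field order for a random-phase model. Duits and Van Peski [DVP] study dimers with Gamma weights on the Aztec diamond, including the free energy and the turning points. These results do not give super-rough fluctuations in the bulk.

### 1.5. Organization of the paper

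Section 2 treats the lattice model and ends with the proof of Theorem 1.1. Section 3 compares $F$ with $R$ and approximates $\sigma$ by smooth functions. The remaining results are proved in Section 4.

### 1.6. Notation and conventions

- $D(p,t)$ is the disc with center $p$ and radius $t$.
- $\operatorname{cof}$ denotes the cofactor matrix, and $\alpha:\alpha'=\operatorname{tr}(\alpha\alpha')$.
- $X_n=O_{\mathbb P}(c_n)$ means that $X_n/c_n$ is tight. $X_n=o_{\mathbb P}(c_n)$ means that $X_n/c_n\to0$ in probability.
- Constants $c,C$ may change from line to line.

## 2. The law of the spectral curve

### 2.1. The Burke property as a spectral identity

Let $m\ge2$ be coprime to $n$. Let $a_{r,i}>0$ for $r\in\mathbb Z/n\mathbb Z$ and $1\le i\le m$. With $(S\psi)_r=\psi_{r-1}$, define

$$
T_i(w)=\operatorname{diag}(a_{\cdot,i})+wS,\qquad M=T_m\cdots T_1,\qquad P(z,W)=\det(1+zM(w)),
$$

where $W=w^n$. Multiplying $w$ by an $n$th root of unity conjugates $M$ by a diagonal matrix, so $P$ is well defined. Until Section 2.5, the symbols $P,R,\sigma,\mu$ refer to this model. On the curve $P=0$, the number $\lambda=-1/z$ is an eigenvalue of $M$.

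The Newton polygon $\Delta$ of $P$ has vertices $(0,0)$, $(n,0)$, $(n,m)$. Its set $I$ of interior lattice points has size $g=(n-1)(m-1)/2$. The boundary coefficients are determined by the *row products* $\prod_ia_{r,i}$ and the *column products* $\prod_ra_{r,i}$.

The periodic Pitman transform refactors $T_{i+1}T_i$ so as to exchange two column products. It preserves $P$ and, by the Burke property, the law of independent Gamma weights. We use the following stronger invariance of the Gamma density.

**Lemma 2.1.** *Let $H=\sum a_{r,i}$. As $w\to\infty$, the matrix $M(w)$ has an eigenvalue*

$$
\lambda=w^m\Bigl(1+\frac H{nw}+O(w^{-2})\Bigr).
\tag{2.1}
$$

*Consequently $H$, the density $\prod a_{r,i}^\theta e^{-\theta a_{r,i}}$, and $\mathcal E=\sum(a_{r,i}-1-\log a_{r,i})$ are functions of $P$.*

*Proof.* Since $m$ and $n$ are coprime, $1$ is a simple eigenvalue of $S^m$. Its left and right eigenvectors are constant. First-order perturbation theory for $w^{-m}M(w)$ gives (2.1). Finally, $\prod a_{r,i}$ is a coefficient of $P$. ∎

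### 2.2. Harnack curves

Up to a monomial and signs of the variables, $P$ is the characteristic polynomial of a dimer model. The graph is the hexagonal lattice with an $n\times m$ fundamental domain, and the edge weights are $a_{r,i},1,1$. The edges of weight one form a single zig-zag path through all vertices, so there is no remaining gauge freedom.

We use the following known results. See [KOS, MR, Pa] for (H1) and (H2). See [KO] for (H3) and (H4), and [GK, BCT, Ol] for their extension to general Newton polygons.

**(H1)** The curve $P=0$ is Harnack, and $\mu=\pi^2dp+\sum_{p\in I}A_p\delta_p$ in the interior of $\Delta$. Here $A_p$ is the area of the *hole* $\{\nabla R=p\}$.

Assume now that the row products are distinct, the column products are distinct, and all $A_p>0$.

**(H2)** The compactified curve $\mathcal C$ is smooth of genus $g$ and has $g+1$ real components.

- For $p\in I$, the map $\operatorname{Log}=(\log|z|,\log|W|)$ sends an oval $O_p$ onto the boundary of the hole $p$.
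- The outer component $O_0$ passes successively through $n$ row punctures, where $W=0$, then $m$ column punctures, where $\lambda=0$, and then one point $\infty$.
- One half $\mathcal C^+$ of the non-real locus is mapped by $\nabla R\circ\operatorname{Log}$ diffeomorphically onto $\operatorname{int}\Delta\setminus I$.

On $\mathcal C^+$, the functions $w$ and $\Lambda=m^{-1}\log\lambda$ have holomorphic branches with

$$
\arg w=\frac\pi n\,\partial_1R,\qquad \operatorname{Im}\Lambda=\frac\pi m\,\partial_2R .
\tag{2.2}
$$

**(H3)** The coordinate $\psi_0$ of the eigenvector of $M$ has exactly $g$ zeros on $\mathcal C\cap(\mathbb C^*)^2$. They are simple, with one point $d_p$ on each oval $O_p$.

**(H4)** Fix the row and column products. The areas $(A_p)$ are smooth global coordinates on the resulting curves, with range $(0,\infty)^I$. The map $a\mapsto(\mathcal C,(d_p))$ is a bijection onto the set of such curves equipped with one point on each oval.

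### 2.3. The hole areas are flat coordinates

Fix distinct row products and distinct column products. Let $\mathbb T_+$ be the set of positive weights with these products. It is a $2g$-dimensional affine space in the variables $\log a_{r,i}$, and we give it Lebesgue measure in those variables. The weights with a singular curve lie in a proper algebraic subset, so they form a null set.

Orient $O_p$ so that $\oint_{O_p}\log|z|\,d\log|W|=A_p$. Define

$$
\nu_q=\frac{\partial\log z}{\partial A_q}\Big|_W\,\frac{dW}W=-\frac{\partial P/\partial A_q}{z\,\partial_zP}\,\frac{dW}W .
$$

The numerator contains only interior monomials. Hence $\nu_q$ is a real holomorphic differential, and $\oint_{O_p}\nu_q=\delta_{pq}$.

**Proposition 2.2.** *In the coordinates $(A,d)$, the measure on $\mathbb T_+$ is a constant multiple of*

$$
\bigl|\det[\nu_q(d_p)]_{p,q\in I}\bigr|\,dA .
\tag{2.3}
$$

*For each $A$, the first factor is a probability measure on $\prod_pO_p$.*

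*Proof.* Let $\mathbb T\cong(\mathbb C^*)^{2g}$ be the complexification of $\mathbb T_+$. By (H3) and Zariski density, the points $d_p=(z_p,W_p)$ are algebraic functions on $\mathbb T$, defined up to permutation. Thus

$$
\varpi=\sum_pd\log z_p\wedge d\log W_p
$$

is a rational two-form on $(\mathbb P^1)^{2g}\supset\mathbb T$. We show that its coefficients in the variables $\log a$ are constant.

Pass to a finite cover on which each $d_p$ is rational. Along a prime divisor on which $(z_p,W_p)$ has orders $(s,t)$, the $p$th summand has at most a logarithmic pole. Its residue is $d\log(W_p^sz_p^{-t})$.

Suppose that the divisor lies over $\mathbb T$ and $(s,t)\ne0$. The coefficients of $P$ are regular there, and its boundary coefficients are constant. The terms of lowest order in $P(z_p,W_p)=0$ must therefore come from a side of $\Delta$. It follows that, on the divisor, $W_p^sz_p^{-t}$ is a power of a root of the fixed polynomial attached to that side. So the residue vanishes.

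Hence $\varpi$ is regular on $\mathbb T$ and has at most logarithmic poles on the boundary. Its coefficients in the basis $d\log a\wedge d\log a'$ have no poles on $(\mathbb P^1)^{2g}$, so they are constant. In particular, $|\varpi^g|$ is a constant multiple of the measure on $\mathbb T_+$.

On the other hand, using $\log|W_p|$ as a local coordinate on $O_p$,

$$
d\log z_p\wedge d\log W_p=\sum_qdA_q\wedge\nu_q(d_p).
$$

So $|\varpi^g|/g!$ equals (2.3).

The determinant in (2.3) never vanishes. Indeed, a real holomorphic differential has an even number of zeros on each oval. If it vanished at every $d_p$, it would have at least $2g>2g-2$ zeros. The integral of the first factor is therefore $|\det[\oint_{O_p}\nu_q]|=1$. Finally, the constant is nonzero by (H4) and Sard's theorem. ∎

### 2.4. The dependence of $H$ on the areas

The function $1/w$ is a local coordinate at $\infty$. Let $d\Omega$ be the real meromorphic differential whose only pole is at $\infty$, such that $d\Omega-dw$ is regular there and all periods over the ovals $O_p$ vanish.

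Its primitive $\Omega$ is single-valued on $\mathcal C^+$, and we take it real on $O_0$. On each $O_p$, the imaginary part of $\Omega$ is a constant $\omega_p$.

For an eigenvector $\psi$ of $M$, put $\psi_{\cdot,i}=T_i\cdots T_1\psi$ and

$$
\zeta_{r,i}=\frac{\psi_{r,i}}{\psi_{r,i-1}}=a_{r,i}+w\,\frac{\psi_{r-1,i-1}}{\psi_{r,i-1}} .
$$

These are meromorphic functions on $\mathcal C$. When $w>0$ and $\psi$ is positive, they are the exponentiated Busemann increments of the periodic polymer. We write $\langle\cdot\rangle$ for the average over $d$ in (2.3), with the curve fixed.

**Lemma 2.3.**

1. *We have $\partial H/\partial A_p=\omega_p/\pi>0$.*
2. *Identify $\mathcal C^+$ with $\operatorname{int}\Delta\setminus I$. Then $\operatorname{Im}\Omega$ is monotone on each horizontal segment at non-integer height.*
3. *For almost every curve, and all $U,U'\in O_0$ that are not punctures,*
$$
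\Omega(U)-\Omega(U')=\langle\zeta_{r,i}(U)-\zeta_{r,i}(U')\rangle .
$$

*Proof.* Let $\nu$ be a real differential whose poles are simple and lie on $O_0\setminus\{\infty\}$. Apply Cauchy's theorem to $\Omega\nu$ on $\mathcal C^+$, indented at the poles, and take imaginary parts. This gives

$$
\sum_p\pm\,\omega_p\oint_{O_p}\nu=\pi\operatorname{Res}_\infty(w\nu)+\pi\sum_U\Omega(U)\operatorname{Res}_U\nu .
\tag{2.4}
$$

**Item 1.** By (2.1), $\operatorname{Res}_\infty(w\nu_p)=\partial H/\partial A_p$. So (2.4) gives $\partial H/\partial A_p=\pm\omega_p/\pi$.

The function $\operatorname{Im}\Omega$ is nonnegative near $\infty$ and vanishes on $O_0$. It cannot attain its minimum on an oval $O_p$, since Hopf's lemma would then give a nonzero period. Hence it is positive on $\mathcal C^+$, and $\omega_p>0$.

The sign of $\partial H/\partial A_p$ is therefore constant on $(0,\infty)^I$. It is positive because $e^{-H}$ is integrable on $\mathbb T_+$, and hence on $(0,\infty)^I$.

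**Item 2.** For real $t\ne0$, the differential $d\Omega-t\,d\Lambda$ has a double pole at $\infty$ and simple poles at the $m$ column punctures. It thus has $2g+m$ zeros.

At least two lie on each $O_p$, because the period vanishes. At least one lies on each of the $m-1$ arcs between consecutive column punctures, because $\operatorname{Re}\Lambda\to-\infty$ at both ends. At most one zero remains, and it is real by symmetry.

The same count shows that the $2g$ zeros of $d\Omega$ are real. So $d\operatorname{Im}\Omega$ is nowhere a multiple of $d\operatorname{Im}\Lambda$ on $\mathcal C^+$. The claim follows from (2.2).

**Item 3.** By cyclic symmetry it suffices to consider $\zeta=\zeta_{0,1}$. It equals $w+O(1)$ at $\infty$. Its poles in $(\mathbb C^*)^2$ are simple and lie among the $d_p$.

For almost every $a$, it is finite at the other punctures. At the puncture of row $r$ we have $\psi_{r+l}=(c_l+o(1))w^l$ for $0\le l<n$. At a column puncture, $\psi$ spans the kernel of $M$. It suffices that the $c_l$, and the coordinates of this kernel vector, are nonzero. After clearing denominators, these quantities are real analytic in $a$. They are nonzero, by positivity, when that row has the largest product or that column has the smallest. So they vanish only on a null set.

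Define tangent vectors $t_p$ at $d_p$ by $\operatorname{Res}_{d_p}(\zeta\nu)=\nu(t_p)$. The residue theorem gives

$$
\sum_p\nu_q(t_p)=-\operatorname{Res}_\infty(w\nu_q),
$$

which does not depend on $d$. Thus the vector field $(t_p)$ on $\prod O_p$ has constant pairing with each of the closed forms $\sum_p\nu_q(d_p)$. Their wedge product is the probability measure in (2.3), so the vector field preserves that measure.

Now take $\nu$ with residues $1,-1$ at $U,U'$ and with zero periods over the ovals. Then $\sum_p\nu(t_p)$ is the derivative of a function along $(t_p)$, so it has mean zero. The residue theorem for $\zeta\nu$ gives

$$
\langle\zeta(U)-\zeta(U')\rangle=-\operatorname{Res}_\infty(w\nu).
$$

By (2.4), the right side is $\Omega(U)-\Omega(U')$. ∎

**Lemma 2.4.** *Fix $n$, $C_0$ and $p=(j,k)$. As $m\to\infty$, uniformly over curves with $\mathcal E<C_0$,*

$$
m\,\frac{\partial H}{\partial A_p}\longrightarrow k .
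$$

*Proof.* By continuity, we may restrict to curves for which Lemma 2.3(3) holds. By Lemma 2.1, all weights with such a curve satisfy

$$
C^{-1}\le a_{r,i}\le C,\qquad\sum(a_{r,i}-1)^2\le C .
\tag{2.5}
$$

For fixed $B_2$, the derivative $\partial_1R$ takes each non-integer value in $(0,n)$ exactly once. By (2.2), $\Omega$ and $\Lambda$ are therefore holomorphic functions of $w$ in the sectors $0<\arg w<\pi/n$ and $\pi-\pi/n<\arg w<\pi$. They have positive imaginary parts there.

Their boundary values are real for real $w$ with $0<|w|<C^{-1}$. For $w>0$, the boundary point corresponds to the Perron eigenvector of $M(w)$. For $w<0$, it corresponds to that of the positive matrix $M(w)^{-1}$.

Fix such a real $w$. If $w>0$, products of $n$ consecutive $T_i(w)$ have entries bounded above and below by positive constants. If $w<0$, the same holds for each $T_i(w)^{-1}$. These matrices contract Hilbert's projective metric uniformly.

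Hence the $\zeta_{r,i}$ are bounded above and below by positive constants. Moreover, for each $\varepsilon>0$ there are $N$ and $\varepsilon'>0$ with the following property. If all weights within $N$ columns of $i$ are within $\varepsilon'$ of $1$, then $|\zeta_{r,i}-1-w|<\varepsilon$. By (2.5), this excludes only boundedly many columns.

Lemma 2.3(3) and the identity $\Lambda=(nm)^{-1}\sum\log\zeta_{r,i}$ now give

$$
\Omega(w)-\Omega(w')\to w-w',\qquad\Lambda(w)\to\log(1+w).
$$

Fix a small $\delta>0$. By reflection, $\Omega$ and $\Lambda$ extend to fixed discs around $\pm\delta$, where they preserve the two half-planes. By normality, the convergence holds near $\pm\delta$ together with derivatives.

Take a non-integer $k'$ close to $k$. Near each of $\pm\delta$ there is a point of $\mathcal C^+$ with $\operatorname{Im}\Lambda=\pi k'/m$. At these two points,

$$
\operatorname{Im}\Omega=(1\pm\delta+o(1))\,\pi k'/m .
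$$

By (2.2), they lie on the horizontal segment at height $k'$, on opposite sides of $(j,k')$. By Lemma 2.3(2), the value of $\operatorname{Im}\Omega$ at $(j,k')$ lies between these two values.

As $k'\to k$, the point $(j,k')$ approaches $O_p$. Hence $|m\omega_p/(\pi k)-1|\le\delta+o(1)$. Let $\delta\to0$ and apply Lemma 2.3(1). ∎

### 2.5. The weak-noise limit (Proof of Theorem 1.1)

Let the $a_{r,i}$ be independent Gamma variables with shape and rate $\theta=m/(\beta^2L)$. Send $m\to\infty$ through integers coprime to $n$.

**The law of the areas.** We have $\mathbb E\mathcal E\le nm/\theta=n\beta^2L$. Fix $C_0$ and a finite set $I_0$ of lattice points in $(0,n)\times(0,\infty)$. Condition on the row and column products, on the areas outside $I_0$, and on the event $\mathcal E<C_0+1$.

By Lemma 2.1 and Proposition 2.2, the remaining areas have density proportional to $e^{-\theta H}$ on the set $\{\mathcal E<C_0+1\}$. By Lemma 2.3(1), this set is closed under decreasing the coordinates. On it, Lemma 2.4 gives

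$$
\theta\frac{\partial H}{\partial A_{j,k}}=\frac{k+o(1)}{\beta^2L},\qquad\frac{\partial\mathcal E}{\partial A_{j,k}}=O(1/m).
$$

If the set contains a point with $\mathcal E\le C_0$, it therefore contains a cube $(0,cm)^{I_0}$. In that case the conditional law converges uniformly, in total variation, to the claimed product of exponentials. Since $\mathbb P(\mathcal E>C_0)\le n\beta^2L/C_0$, the unconditional law has the same limit.

**Convergence of the measures.** By Donsker's theorem and Skorokhod representation, we may assume that almost surely

$$
\sum_{i\le mx/L}\log a_{r,i}\to\beta Y_r(x)-\beta^2x/2
$$

uniformly on $[0,L]$.

The coefficient of $w^N$ in an entry of $e^{\beta^2L/2}M(Lw/m)$ is then a Riemann sum converging to a single-line partition function with $N$ jumps. It is bounded by $C^{N+1}/N!$, with $C$ random. So the matrices converge locally uniformly in $w$.

By the Karlin–McGregor formula, the determinant $\det(1+z\,\cdot)$ of the limit is the function $P$ in (1.1). The sign arises because a configuration with winding $(j,k)$ permutes its lines by the $k$th power of a $j$-cycle.

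The rescaled Ronkin functions thus converge locally uniformly to $R$. Rescaling $z$ and $W$ translates a Ronkin function and leaves the measure in (H1) unchanged. The Legendre transforms converge locally uniformly in the interior of the domain of $\sigma$, so their Monge–Ampère measures converge weakly there.

It remains to check that this domain contains $(0,n)\times(0,\infty)$. Write $P=\sum c_j(W)z^j$, and let $m_j(t)$ be the mean of $\log|c_j|$ over $|W|=e^t$. Mahler's coefficient inequality gives

$$
R(B)\ge jB_1+m_j(B_2)-n\log2 .
$$

Each $m_j$ is bounded below, since $c_j(0)>0$. For $0<j<n$, the function $c_j$ is transcendental of order less than one. It has infinitely many zeros, so $m_j$ grows superlinearly.

Thus $\sigma$ is finite at $(0,0)$, at $(n,0)$, and at every $(j,k)$ with $0<j<n$ and $k\ge0$. The convex hull of these points contains the half-strip. ∎

## 3. Estimates for the Monge–Ampère equation

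We return to the model of Section 1 with $L=n$.

### 3.1. Comparison of the free energy and the Ronkin function

**Lemma 3.1.** *Let $K\subset\mathbb R^2$ be compact with positive area. Then*

$$
0\le R\le F,\qquad\operatorname{Var}F(B)\le\beta^2n^2,\qquad\mathbb E\int_{nK}(F-R)\,dB\le Cn^2 .
$$

*If $b$ is uniform on $K$ and $J$ is sampled from $Q_b$, then $J-\nabla R(nb)=O_{\mathbb P}(1)$.*

*Proof.* The first assertion follows from $P(0,0)=1$ and the triangle inequality. The second is the Gaussian Poincaré inequality, since the derivative of $F$ in the noise is $\beta$ times an occupation probability. Dropping the non-intersection constraint and using Jensen's inequality gives

$$
\mathbb EF(B)\le Cn^2(1+e^{B_2/n})\qquad\text{for }B_1\le Cn .
\tag{3.1}
$$

The sum $e^F$ is a combination of the four values $P(\pm e^{B_1},\pm e^{B_2})$ with coefficients $\pm\frac12$. Hence $F\le\log2+\max\log|P|$, where the maximum is over the torus in (1.1).

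We compare this maximum with the mean, one variable at a time. Let $u$ be subharmonic on $\mathbb C$, of order less than one and finite at $0$. Let $\bar u(t)$ be its mean over the circle of radius $e^t$. The Riesz representation gives

$$
\max_{|z|=e^t}u-\bar u(t)\le\int e^{-|t-s|}\,d\bar u'(s).
\tag{3.2}
$$

First apply this to $\log|P(\cdot,W)|$. Since $P$ has degree $n$ in $z$, the right side has integral at most $2n$ over $t\in\mathbb R$.

Next apply it to $u(W)=\max_{|z|=e^{B_1}}\log|P|$. Here $0\le\bar u'(s)\le F(B_1,s+n)/n$. The integral of (3.2) over $t\le T$ is at most

$$
2\int_T^\infty e^{T-s}\,\bar u'(s)\,ds .
$$

For $T=Cn$, its expectation is $O(n)$ by (3.1). Integrating each of the two bounds over the remaining coordinate of $B$ proves the third assertion.

Finally, let $e$ be a coordinate vector or its negative, and put $B=nb$. By convexity of $R$,

$$
\log Q_b\bigl[e^{e\cdot(J-\nabla R(B))}\bigr]\le(F-R)(B+e)+R(B+e)+R(B-e)-2R(B).
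$$

By (3.1) and convexity, $|\nabla R|=O_{\mathbb P}(n)$ uniformly near $nK$. So the right side has integral $O_{\mathbb P}(n^2)$ over $nK$. Markov's inequality completes the proof. ∎

### 3.2. Approximation by smooth solutions

We use three standard facts about Alexandrov solutions [Fi].

- Monge–Ampère measures are weakly continuous under locally uniform convergence.
- The Dirichlet problem on a disc is solvable and obeys the comparison principle.
- In two dimensions, a solution with smooth positive right side is strictly convex and smooth. Interior estimates depend only on its Lipschitz bound and on the right side.

For a convex function $\sigma$ and $c\in\mathbb R^2$, we also have

$$
\sup_{B\in\partial\sigma(p)}|B-c|\le C\int_{D(p,1)}|\nabla\sigma-c|,\qquad
\operatorname*{osc}_{D(p,t)}\nabla\sigma\le\frac Ct\int_{D(p,2t)}\Delta\sigma .
\tag{3.3}
$$

The first inequality follows from monotonicity of $\nabla\sigma$. The second follows from the first by scaling and the Poincaré inequality.

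Let $\gamma(p)=\pi^2+\beta^2n/p_2$, and let $\varrho$ be the indicator of the unit square centered at $0$. Below, $D_t=D(p_0,t)$ and $r$ is large. We assume $D_{4r}\subset nK_0$ for a fixed compact set $K_0\subset(0,1)\times(0,\infty)$.

**Lemma 3.2.** *Let $N\ge1$. Suppose that*

1. *$\operatorname{osc}_{D_{2r}}\nabla\sigma\le C_0r$;*
2. *every unit disc in $D_{2r}$ has $\mu$-mass at most $N$, and $\mu*\varrho-\gamma=\operatorname{div}X$ on $D_r$ with $|X|\le N$.*

*Let $\bar\sigma$ solve $\det D^2\bar\sigma=\gamma$ in $D_r$, with $\bar\sigma=\sigma$ on $\partial D_r$. Then, on $D_{r/2}$,*

$$
C^{-1}\le D^2\bar\sigma\le C,\qquad|D^3\bar\sigma|\le C/r,\qquad
\int_{D_{r/2}}|\nabla(\sigma-\bar\sigma)|^2\le CN^2r^2 .
$$

*The constant depends only on $C_0$, $K_0$ and $\beta$.*

*Proof.* Subtract an affine function so that $|\nabla\sigma|\le C_0r$. By comparison,

$$
\bar\sigma\ge\sigma+C(|\cdot-p_0|^2-r^2),
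$$

with equality on $\partial D_r$. Following a supporting plane of $\bar\sigma$ to the boundary in its direction of steepest ascent gives $|\nabla\bar\sigma|\le Cr$. The pointwise estimates follow by rescaling and interior regularity. We also obtain $\int_{D_r}(\Delta\sigma+\Delta\bar\sigma)\le Cr^2$.

Put $u=\sigma-\bar\sigma$, extended by zero outside $D_r$, and

$$
E=\int_{D_r}\operatorname{cof}(D^2\bar\sigma)\nabla u\cdot\nabla u .
$$

For smooth functions in two dimensions,

$$
\det D^2\sigma-\det D^2\bar\sigma=\tfrac12\operatorname{div}\bigl(\operatorname{cof}(D^2\sigma+D^2\bar\sigma)\nabla u\bigr).
$$

Apply this with $\sigma$ mollified, and test against $\operatorname{sign}(u)(|u|-t)_+$, which has compact support. Drop the nonnegative term containing $\operatorname{cof}D^2\sigma$. Removing the mollification and then letting $t\to0$ gives

$$
\tfrac12E\le\int u\,d(\gamma-\mu)=\int X\cdot\nabla u+\int(u*\varrho-u)\,d\mu .
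$$

Since $\operatorname{cof}D^2\bar\sigma\ge\gamma/\Delta\bar\sigma$, Cauchy–Schwarz bounds the first term by $CNr\sqrt E$.

For the second term, $|u|\le Cr$ within a bounded distance of $\partial D_r$, and that layer has mass at most $CNr$. Elsewhere, (3.3) gives

$$
|u*\varrho-u|(p)\le C\int_{D(p,2)}(\Delta\sigma+\Delta\bar\sigma).
$$

The second term is thus at most $CNr^2$. Hence $E\le CN^2r^2$, and ellipticity on $D_{r/2}$ finishes the proof. ∎

**Lemma 3.3.** *Hypothesis 2 of Lemma 3.2 holds with $N=\log^3r$ with probability tending to one as $r\to\infty$, uniformly in $n$ and $p_0$.*

*Proof.* Take

$$
X(x)=\frac1{2\pi}\int_{D_r}\frac{x-y}{|x-y|^2}\,(\mu*\varrho-\gamma)(y)\,dy .
$$

By Theorem 1.1, $\mathbb E(\mu*\varrho)-\gamma=O(1/n)$, so $\mathbb EX$ is bounded. The centered part of $X(x)$ is a sum of independent centered exponentials, with coefficients $O((1+|x-q|)^{-1})$.

By Bernstein's inequality and a union bound, with probability tending to one, all the $A_q$ and all the values $|X(q)|$ at lattice points of $D_{2r}$ are at most $C\log r$. On this event, $X$ changes by at most $C\log^2r$ over unit distances. ∎

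## 4. Proofs of the main theorems

### 4.1. The limiting free energy

*Proof of Theorem 1.2.* By (3.1) and convexity, $n^{-2}\mathbb EF(n\,\cdot)$ has subsequential limits. Let $\mathfrak f$ be one of them, with Legendre transform $\mathfrak s$. By Lemma 3.1 and convexity, both $n^{-2}F(n\,\cdot)$ and $n^{-2}R(n\,\cdot)$ converge to $\mathfrak f$ along the subsequence, locally uniformly in probability.

At $\beta=0$ the single-line transfer matrix is $e^{nwS}$. This gives

$$
\mathfrak f_0(b)=\frac1{2\pi}\int_0^{2\pi}(b_1+e^{b_2}\cos\phi)_+\,d\phi,\qquad
\mathfrak s_0(\rho,\kappa)=\kappa\Bigl(\log\frac{\pi\kappa}{\sin\pi\rho}-1\Bigr).
$$

We claim that

$$
0\le\mathfrak s_0-\mathfrak s\le\min(\beta^2/2,\ C\beta\sqrt\kappa).
\tag{4.1}
$$

The bounds $0$ and $\beta^2/2$ follow from Jensen's inequality.

For the last bound, note that each row is occupied on at most $k+1$ intervals. Subdivide these intervals by a grid of mesh $t^2$, and bound each Brownian increment $y$ by $t+|y|^3/t^2$. The third power of the Brownian 3-variation on a grid cell has mean $Ct^3$. Hence, for all configurations simultaneously,

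$$
\mathcal H\le n(k+1)t+V_t,\qquad\mathbb EV_t\le Cn^2/t
$$

when $n\ge t^2$. Thus $\mathfrak f(b)\le\mathfrak f_0(b_1,b_2+\beta t)+C\beta/t$. Taking Legendre transforms and optimizing over $t$ gives (4.1).

By Theorem 1.1, the law of large numbers and weak continuity,

$$
\det D^2\mathfrak s=\pi^2+\beta^2/\kappa\qquad\text{on }(0,1)\times(0,\infty).
$$

So $\mathfrak s$ is smooth and strictly convex there. By (4.1), it tends to infinity as $\rho\to0$ or $1$. Its partial Legendre transform $\Phi(x,\kappa)=\sup_\rho(x\rho-\mathfrak s(\rho,\kappa))$ is therefore smooth on $\mathbb R\times(0,\infty)$, and

$$
\Phi_{\kappa\kappa}+(\pi^2+\beta^2/\kappa)\,\Phi_{xx}=0 .
$$

For two subsequential limits, the difference $\Phi-\Phi'$ is a bounded solution of this linear equation. By the maximum principle on horizontal strips, $\sup_x|\Phi-\Phi'|$ is convex in $\kappa$. By (4.1), it is bounded and tends to zero as $\kappa\to0$. It therefore vanishes, and the limit is unique.

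The remaining assertions hold with $\mathcal U=\nabla\mathfrak s((0,1)\times(0,\infty))$. ∎

### 4.2. Fluctuations of the winding

*Proof of Theorem 1.3.* It suffices to take $b$ uniform on a small square $K\subset\mathcal U$. We may assume that $\nabla\mathfrak f(K)\subset D(p_*,r_*/16)$, where $D(p_*,8r_*)$ has compact closure in $(0,1)\times(0,\infty)$. Write $D_t=D(np_*,t)$ and $r=r_*n$. We use the scales

$$
r_1=\log^{10}n,\qquad r_0=r_1^2,\qquad r_2=n/r_1 .
$$

Primes refer to the second environment. Put $B=nb$, $p=\nabla R(B)$ and $p'=\nabla R'(B)$. By Lemma 3.1, it suffices to treat $p-p'$.

Convergence of convex functions gives $p/n-\nabla\mathfrak f(b)\to0$ in probability, uniformly in $b\in K$, and likewise for $p'$. With probability tending to one, the following hold in both environments:

- $p\in D_{r/8}$ for all $b\in K$, and $|\nabla\sigma|\le Cn$ on $D_{4r}$;
- every disc of radius $r_1$ in $D_r$ has $\mu$-mass at most $Cr_1^2$.

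We work on this event. Given the environments, the law of $p$ is at most $Cn^{-2}\mu$. Consequently, for functions $\mathcal K,f\ge0$,

$$
\mathbb E\bigl[(\mathcal K*f)(p)\mid\text{environments}\bigr]\le Cn^{-2}\,\|f\|_{L^1}\int\sup_{|y|\le r_1}\mathcal K(x+y)\,dx .
\tag{4.2}
$$

Let $\eta$ be a smooth radial mollifier at scale $r_1$, and set $\sigma_*=\sigma*\eta$.

**Step 1: Small scales.** We show that

$$
B-\nabla\sigma_*(p)=O_{\mathbb P}\bigl((\log\log n)^6\bigr).
\tag{4.3}
$$

Cover $D_{r/8}$ by a regular grid of discs of radius $r_0/4$. Call a disc good if Lemma 3.2 applies to the concentric disc of radius $r_0$, with constant $C_0$ and $N=\log^3r_0$.

We have $\int_{D_r}\Delta\sigma\le Cn^2$. By (3.3) and Lemma 3.3, the fraction of bad discs is at most $C/C_0+o_{\mathbb P}(1)$. Each disc has mass at most $Cr_0^2$, so the same bound holds for the conditional probability that $p$ lies in a bad disc.

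On a good disc, let $u=\sigma-\bar\sigma$. There $|\nabla\bar\sigma*\eta-\nabla\bar\sigma|\le Cr_1^2/r_0=C$. Since $B\in\partial\sigma(p)$, the first inequality in (3.3) gives

$$
|B-\nabla\sigma_*(p)|\le C+C\int_{D(p,1)}|\nabla u|+(|\nabla u|*\eta)(p).
$$

By Lemma 3.2, the $\mu$-integral of the right side over the disc is at most $CN^2r_0^2$. Summing over good discs and taking $C_0$ large proves (4.3). The same estimate holds in the second environment.

**Step 2: Linearization.** Apply Lemmas 3.2 and 3.3 on $D_r$ in both environments. Write

$$
\sigma=\bar\sigma+u,\qquad\sigma'=\bar\sigma'+u',\qquad v=\sigma-\sigma',\qquad
\alpha=\tfrac12\operatorname{cof}(D^2\bar\sigma+D^2\bar\sigma').
$$

By comparison, $n^{-2}\bar\sigma(n\,\cdot)\to\mathfrak s$. The third-derivative bound then gives

$$
D^2\bar\sigma(x)-D^2\mathfrak s(x/n)=o_{\mathbb P}(1)\quad\text{uniformly on }D_{r/4},
\tag{4.4}
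$$

and likewise for $\bar\sigma'$. We also claim that

$$
\int_{D_r}|v|=O_{\mathbb P}(n^3),\qquad
\int_{D_{r/4}}\bigl(|\nabla u|^2+|\nabla u'|^2+|\nabla v|^2\bigr)=O_{\mathbb P}(n^2\log^6n).
\tag{4.5}
$$

For the first bound, Legendre duality gives $v(x)\le(R'-R)(\nabla\sigma(x))$. Since $\mu\ge\pi^2dp$, the image of Lebesgue measure under $\nabla\sigma$ has density at most $\pi^{-2}$. Lemma 3.1 and symmetry now give the bound.

For the second, Lemma 3.2 controls $u$ and $u'$. The function $\bar\sigma-\bar\sigma'=v-u+u'$ solves $\alpha:D^2(\bar\sigma-\bar\sigma')=0$. The interior gradient estimate and the Poincaré inequality bound its gradient on $D_{r/4}$ by $O_{\mathbb P}(\log^3n)$. This proves (4.5).

For a test function $\phi$, we have

$$
\int\phi\,d\mu=-\frac12\int\operatorname{cof}(D^2\phi)\nabla\sigma\cdot\nabla\sigma .
$$

This holds for smooth $\sigma$ by integration by parts, and in general by approximation. Subtract the identity for $\sigma'$ and integrate the smooth part by parts. We obtain

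$$
\int\phi\,d(\mu-\mu')=-\int\alpha\nabla\phi\cdot\nabla v-\frac12\int\operatorname{cof}(D^2\phi)\nabla(u+u')\cdot\nabla v .
\tag{4.6}
$$

For a constant positive definite matrix $\alpha_0$, let $G_{\alpha_0}$ be the fundamental solution of $\alpha_0:D^2$. Let $\chi$ be a smooth radial cutoff, equal to one near $0$ and supported in $D(0,r_*/8)$. Define

$$
\phi_{p,\alpha_0}(x)=\chi\Bigl(\frac{x-p}n\Bigr)(\nabla G_{\alpha_0}*\eta)(x-p),\qquad
\Xi(p,\alpha_0)=\sum_q(A_q-A_q')\,\phi_{p,\alpha_0}(q).
$$

Then $|D^l\phi|\le C(r_1+|x-p|)^{-1-l}$. Apply (4.6) to each component of $\phi$, with $\alpha_0=\alpha(p)$. There are three contributions.

*The constant-coefficient term.* We have $\alpha_0:D^2\phi=\nabla\eta(\cdot-p)+O(n^{-3})$. By (4.5), this term equals $-(\nabla v*\eta)(p)+O_{\mathbb P}(1)$.

*The term containing $\alpha-\alpha_0$.* Here $|\alpha(x)-\alpha_0|\le C|x-p|/n$. Split the integral with a smooth cutoff at distance $r_2$ from $p$, and integrate the outer part by parts. The result is bounded by

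$$
\frac Cn\int_{|x-p|\le2r_2}\frac{|\nabla v|}{r_1+|x-p|}\,dx
+\frac Cn\int_{r_2\le|x-p|\le r/8}\frac{|v|}{|x-p|^2}\,dx .
$$

By (4.2) and (4.5), these two terms are $O_{\mathbb P}(r_1^{-1}\log^3n)$ and $O_{\mathbb P}(\log r_1)$.

*The quadratic term.* The kernel $(r_1+|x|)^{-3}$ has integral $O(1/r_1)$. By (4.2) and (4.5), this term is $O_{\mathbb P}(r_1^{-1}\log^6n)$.

Altogether,

$$
\nabla\sigma_*(p)-\nabla\sigma_*'(p)=-\Xi(p,\alpha(p))+O_{\mathbb P}(\log\log n).
\tag{4.7}
$$

**Step 3: The Gaussian limit.** For deterministic $x$, each derivative of $\Xi(x,\alpha_0)$ in $\alpha_0$ has $L^2$ norm $O(\sqrt{\log n})$, locally uniformly in $\alpha_0$. By Sobolev embedding, the same bound holds for the Lipschitz constant of $\Xi(x,\cdot)$ on a compact set of matrices.

This Lipschitz constant remains $O_{\mathbb P}(\sqrt{\log n})$ at $x=p$. To see this, integrate against $n^{-2}\mu$ and use Cauchy–Schwarz with $\mathbb EA_q^2\le C$. By (4.4), we may therefore replace $\Xi(p,\alpha(p))$ by $\Xi(p)$ at a cost $o_{\mathbb P}(\sqrt{\log n})$, where

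$$
\Xi(x)=\Xi\bigl(x,\operatorname{cof}D^2\mathfrak s(x/n)\bigr).
$$

Suppose that $x/n\to(\rho,\kappa)$ deterministically. Put $\mathsf H=D^2\mathfrak s(\rho,\kappa)$ and $s=\beta^2/\kappa$. A linear change of variables gives

$$
\int_{r_1<|y|<n}\nabla G_{\alpha_0}\otimes\nabla G_{\alpha_0}\,dy\sim\frac{\log n}{4\pi}\,\frac{\alpha_0^{-1}}{\sqrt{\det\alpha_0}} .
$$

Also, $\operatorname{Var}(A_q-A_q')=2s^2+o(1)+O(|q-x|/n)$. Lyapunov's theorem shows that $\Xi(x)/\sqrt{\log n}$ converges to a centered Gaussian vector with covariance

$$
\frac{s^2}{2\pi}\,\frac{\mathsf H}{(\det\mathsf H)^{3/2}} .
\tag{4.8}
$$

We pass to the random point $p$. Let $\Theta$ be continuous with compact support in $\operatorname{int}K\times\mathbb R^2$. Since $b=\nabla\mathfrak s(p/n)+o_{\mathbb P}(1)$,

$$
|K|\;\mathbb E\,\Theta\Bigl(b,\frac{\Xi(p)}{\sqrt{\log n}}\Bigr)
=n^{-2}\,\mathbb E\int\Theta\Bigl(\nabla\mathfrak s(x/n),\frac{\Xi(x)}{\sqrt{\log n}}\Bigr)\mu(dx)+o(1).
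$$

The kernel $\nabla G*\eta$ is odd, so $\Xi(q)$ is independent of $A_q$. We may thus replace $\mu$ by $\mathbb E\mu$, whose rescaling converges to $\det D^2\mathfrak s\,dp$.

Changing variables by $\nabla\mathfrak s$ proves the joint convergence of $(b,\Xi(p)/\sqrt{\log n})$. Given $b$, the limit is Gaussian with covariance (4.8) at $(\rho,\kappa)=\nabla\mathfrak f(b)$.

**Step 4: Inversion.** By (4.3) in both environments and (4.7),

$$
\nabla\sigma_*'(p')-\nabla\sigma_*'(p)=-\Xi(p)+o_{\mathbb P}(\sqrt{\log n}).
\tag{4.9}
$$

By (4.2), (4.4) and (4.5),

$$
\sup_{D(p,r_1)}|D^2\sigma_*'-\mathsf H|\le o_{\mathbb P}(1)+Cr_1^{-3}\int_{D(p,2r_1)}|\nabla u'|=o_{\mathbb P}(1).
$$

If $|p'-p|\ge r_1$, convexity would make the left side of (4.9) at least $cr_1$ in norm. This has probability tending to zero. Hence

$$
p-p'=\mathsf H^{-1}\Xi(p)+o_{\mathbb P}(\sqrt{\log n}).
$$

Finally, $\mathsf H^{-1}=D^2\mathfrak f(b)$ and $\det\mathsf H=\pi^2+s$. By (4.8), the limiting covariance is

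$$
\frac1{2\pi}\Bigl(\frac s{\pi^2+s}\Bigr)^2\frac{D^2\mathfrak f}{\sqrt{\det D^2\mathfrak f}}=2\Sigma(b).\qquad∎
$$

*Proof of Corollary 1.4.* The law of $\xi$, averaged over the environment, is invariant under translations of the torus. The average of $X_\varphi$ over these translations is $\bar\varphi_n\,j$, where $\bar\varphi_n\to\int\varphi$. By convexity of the variance,

$$
\operatorname{Var}_b(X_\varphi)\ge\bar\varphi_n^2\operatorname{Var}_b(j)=\tfrac12\bar\varphi_n^2\,\mathbb E\bigl[(j-j')^2\mid b\bigr].
$$

Apply Theorem 1.3 with $b$ uniform on $K$, and then Fatou's lemma. ∎
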